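\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{quest}{Question}
\newtheorem{corollary}{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmACW}{Theorem (Avila--Crovisier--Wilkinson)}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\sP}{\mathsf P}
\newcommand{\sK}{\mathsf K}
\newcommand{\sF}{\mathsf F}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}
\title{Every zero entropy system has a conservative $C^1$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every aperiodic measure-preserving transformation of zero entropy is isomorphic to a volume-preserving $C^1$ diffeomorphism of a fixed torus. This solves the zero entropy case of von Neumann's realization problem in class $C^1$.
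\end{abstract}
\maketitle

\section*{Introduction}

Ergodic theory began with the volume-preserving motions of mechanics, but its objects are abstract. A \emph{system} is an invertible measure-preserving map $T$ of a standard probability space $(X,\mu)$. It is \emph{aperiodic} if its periodic points have measure zero, as happens whenever $T$ is ergodic and $\mu$ has no atoms. A \emph{conservative $C^r$ model} of $T$ is a $C^r$ diffeomorphism of a compact manifold which preserves a smooth volume and is, with respect to that volume, measurably isomorphic to $T$.

Which systems have such a model? The question goes back to von Neumann \cite[p.~590]{vN}, who suggested in 1932 that every measurable flow should be isomorphic to a continuous one, and perhaps to a continuously differentiable one. Kushnirenko \cite{Ku} found that a differentiable model forces finite entropy. Lind and Thouvenot \cite{LT} showed that every aperiodic ergodic system of finite entropy is modeled by an area-preserving \emph{homeomorphism} of $\T^2$. One can also use a toral automorphism if singular measures are allowed (see \cite{LT,QS}).

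In class $C^\infty$, the method of Anosov and Katok \cite{AK,FK} realizes many special systems, among them the circular systems of Foreman and Weiss \cite{FW}. The general answer, however, is negative according to a recent preprint \cite{OAI}, which constructs an ergodic system of \emph{zero} entropy with no conservative $C^\infty$ model in any dimension. We show that nothing of the kind exists in the regularity that von Neumann mentioned.

\begin{thmA}
Every aperiodic system of zero entropy has a conservative $C^1$ model.
\end{thmA}

Zero entropy has a special place in the $C^1$ theory because of the following dichotomy \cite{ACW}, due on surfaces to Ma\~n\'e and Bochi \cite{Bo}.

\begin{thmACW}
For a $C^1$-generic volume-preserving diffeomorphism of a closed connected manifold, one of two things happens: it is ergodic and nonuniformly Anosov, or its Lyapunov exponents are zero almost everywhere.
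\end{thmACW}

The second alternative describes the derivative, and one may ask what it implies about the measurable dynamics of a diffeomorphism, generic or not. Our main result says that it implies nothing beyond zero entropy, even near the identity of one fixed manifold.

\begin{thmB}
Let $T$ be an aperiodic system of zero entropy. Every $C^1$ neighborhood of the identity of $\T^{49}$ contains a diffeomorphism $f$ which preserves Lebesgue measure, is isomorphic to $T$, and satisfies
\[
\lim_{n\to\pm\infty}\frac1n\log\sup_x\|D_xf^n\|=0.
\]
\end{thmB}

No rate of entropy convergence, rigidity or arithmetic condition is assumed. The theorem applies to all rank one systems, to all aperiodic systems with singular spectrum, and to the generic measure-preserving transformation. It has the following consequences.

\begin{corollary}
An aperiodic system has a conservative $C^1$ model whose Lyapunov exponents vanish almost everywhere if and only if its entropy is zero.
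\end{corollary}

\begin{corollary}
The product of an aperiodic zero entropy system and a Bernoulli shift of finite entropy has a conservative $C^1$ model.
\end{corollary}

\subsection*{Discussion and questions}
Applied to the example of \cite{OAI}, Theorem B gives an ergodic conservative $C^1$ diffeomorphism which is not isomorphic to any conservative $C^\infty$ diffeomorphism. Our proofs do not use that preprint.

We do not settle the case of positive entropy. Theorem C below has no entropy hypothesis, but zero entropy is essential when we pass from approximate models to an exact one.

\begin{quest}
Does every aperiodic ergodic system of finite entropy have a conservative $C^1$ model?
\end{quest}

The dimension $49$ comes from giving each task in the construction its own coordinates.

\begin{quest}
Does Theorem B hold on every closed connected manifold of dimension at least two? Are the models of a given $T$ dense among the conservative diffeomorphisms with no dominated splitting?
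\end{quest}

\section{The main technique: incompressible flows with prescribed itineraries}

In the usual Anosov--Katok construction, convergence comes from making each new perturbation extremely slow. An arbitrary system of zero entropy does not allow this, since it may have new structure at every time scale. We need perturbations whose size is independent of the length of time during which they control the orbits.

Let $N=\T^{23}$. A \emph{bit of depth $j$} of a point of a torus or a cube is the $j$th binary digit of one of its coordinates.

\begin{thmC}
For every $\eta>0$ there is $C(\eta)$ such that, for every $r\ge1$, some list of $r$ distinct bits of depth at most $C(\eta)r$ defines a map $\pi_r\colon N\to\{0,1\}^r$ with the following property.

Let $(\omega_i)_{i\in\Z}$ be a stationary process with $\omega_0$ uniformly distributed in $\{0,1\}^r$, and let $m\ge1$. Then there are a smooth divergence-free vector field $V$ on $N$, with flow $\Psi^t$, and a coupling of $(\omega_i)$ with a uniformly distributed point $w\in N$, such that
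\[
\|V\|_{C^1}\le C(\eta)r\qquad\text{and}\qquad
\mathbb P\big(\pi_r(\Psi^iw)\ne\omega_i\big)<\eta\quad\text{for }0\le i\le m.
\]
\end{thmC}

The content of the theorem is that the bound depends neither on $m$ nor on the process. A process with uniform marginals is a discrete form of a generalized incompressible flow in the sense of Brenier \cite{Br}. Shnirelman \cite{Shn} approximated those by smooth flows with control of the kinetic energy. Here we control the supremum of the gradient.

We use the digits of a point as a memory, as in Moore's generalized shifts \cite{Moo}. As in the simulation of Hennie and Stearns \cite{HS}, the information needed within time $2^k$ is kept at depth about $2^k$. Rearranging that part of the memory once in every $2^k$ steps requires a gradient of order one. Adding over the levels would give a bound of order $\log m$. Two ideas remove this factor.

First, all levels move their data with the same hyperbolic shift. Second, we introduce correlations one scale at a time, in a nonlinear version of Levinson's recursion in linear prediction \cite{Le}. Before each step the data are masked by a random translation, as in a Feistel network \cite{LR}. A correlation can then be created by permuting a number of digits comparable to the mutual information it carries. This information is summable over the levels along every orbit (Lemma~\ref{l.sum}), so the permutations can be fitted into the available time by a priority rule of the type studied in \cite{LL}.

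To deduce Theorem B we run the flow of Theorem C for a long time and then rewind it quickly. This restores exact periodicity, also on the orbits where the flow went wrong, and the next step can use all of the volume again. Because the entropy is zero, a whole run can be announced in a short initial segment. This makes the next perturbation small.

\section{From itineraries to isomorphisms}

Here we deduce Theorem B from Theorem C.

\subsection{Preliminaries}\label{ss.prelim}
We use the following consequence of the disc theorem and Moser's theorem \cite{Mo,Kr}, which we call the \emph{extension lemma}. Suppose that finitely many disjoint compact boxes in an open box $U\subset\R^d$, $d\ge2$, are smoothly embedded in $U$, with disjoint images, preserving volume and orientation. Then these embeddings extend to the time-one map of a smooth, compactly supported, volume-preserving isotopy of $U$.

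The next lemma is proved in Section~\ref{ss.geo}.

\begin{lemma}\label{l.bits}
Let $G_*$ be a permutation of the bits of depth at most $n$ of $N\times N$, and let $\eta,\delta>0$. There is a smooth isotopy $(G_t)_{0\le t\le1}$ from the identity, with $G_1$ within $\delta$ of $G_*$ outside a set of measure $\eta$, generated by a divergence-free field whose $C^1$ norm in space and time is at most $C(\eta)n$.
\end{lemma}

A partition is a measurable map to a finite set. A partition of a torus is \emph{regular} if its atoms have boundaries of measure zero. Two random words are \emph{$\delta$-close} if the expected proportion of places where they differ is at most $\delta$. Two laws are $\delta$-close if they have such a coupling. We recall three standard facts.

\begin{enumerate}
\item[(F1)] As $X$ has no atoms, every coupling of a partition of $X$ with a finite-valued random variable is realized by a function on $X$.
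\item[(F2)] For a finite-valued stationary process of zero entropy and fixed $\eta>0$, some set of $e^{o(n)}$ words of length $n$ has probability at least $1-\eta$. This is Markov's inequality for the information function.
\item[(F3)] Let $(P_t,Z_t)$ be a finite-valued stationary process, with $(P_t)$ distributed as $(P\circ T^t)$ for a partition $P$. For each $n$ there is a partition $\tilde P$ such that the law of $(P\circ T^t,\tilde P\circ T^t)_{0\le t<n}$ is as close as we wish to that of $(P_t,Z_t)_{0\le t<n}$. Indeed, the strong Rokhlin lemma \cite{Sh} gives an arbitrarily high tower of almost full measure whose base is independent of the $P$-name along the tower. Apply (F1) on the base to assign $Z$-names to its columns.
\end{enumerate}

\subsection{The induction}
Write the points of $M=\T^3\times N\times N=\T^{49}$ as $(\varphi,\theta,e,z,w)$. For $q$ dividing $n$, let $R_{q,n}$ be the translation by $(1/q,1/n,0,0,0)$. The first $n$ iterates of
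\[
B_{q,n}=\{0\le\varphi<1/q,\ 0\le\theta<q/n\}
\]
partition $M$. Let $\cD_r$ be the set of dyadic cubes of $N$ of generation $r$, that is, of side $2^{-r}$. For $\omega\in\cD_r$, let $\omega*z$ be the point of $\omega$ whose bits of depth greater than $r$ are those of $z$.

Let $\cE_k$ be the dyadic partition of $M$ of generation $k$. Fix increasing partitions $P^*_k$ generating the $\sigma$-algebra of $X$, with $P_0^*$ trivial. Put $\eta_k=2^{-k-10}$, and let $C_*$ be a large absolute constant.

A \emph{stage of order $k$} consists of integers $q\mid n$ and $r\geq 1$, a smooth volume-preserving diffeomorphism $H$ of $M$, a regular partition $Q\colon M\to A$, a partition $P\colon X\to A$ refining $P^*_k$, a uniformly distributed map $\omega\colon X\to\cD_r$, and a number $\Lambda$. With $R=R_{q,n}$, we require:
\begin{enumerate}
\item[(S1)] If $x$ has law $\mu$, and $(\varphi,\theta,e,z,w)\in B_{q,n}$ and $0\le j<n$ are uniform, all independently, then with probability at least $1-C_*\eta_k$,
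\[
Q\big(HR^j(\varphi,\theta,e,\omega(x)*z,w)\big)=P(T^jx).
\]
\item[(S2)] Outside a set of measure $\eta_{k+1}$, the map $(Q\vee\cE_k)\circ H$ agrees with a function of $(\varphi,\theta,z)$.
\item[(S3)] We have $q/n\le\eta_{k+1}/100$, and the first two derivatives of $H$ are bounded by $\Lambda$ on $\{|\theta|\le\eta_{k+1}\}$.
\end{enumerate}
The diffeomorphism of the stage is $f=HRH^{-1}$.

\begin{proposition}\label{p.step}
There are constants $C(k,\Lambda)$ with the following property. Consider a stage of order $k$ with $C(k,\Lambda)r/n\le1$, and any positive function $\epsilon_0(\cdot)$. Then there is a stage of order $k+1$, denoted by primes, such that:
\begin{enumerate}
\item[1.] $d_{C^1}(f,f')$ and $d_{C^1}(R,H^{-1}f'H)$ are at most $C(k,\Lambda)r/n$;
\item[2.] $r'/n'\le\epsilon_0(\Lambda')$;
\item[3.] $Q'$ refines $\cE_k$, and there is a map $\mathrm{pr}\colon A'\to A$ with $\mathrm{pr}\circ Q'=Q$ and $\mu(\mathrm{pr}\circ P'\ne P)\le(C_*+2)\eta_k$.
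\end{enumerate}
\end{proposition}

\begin{proof}
Put $\eta=\eta_{k+1}$ and $\tilde Q=Q\vee\cE_k$. The constants in $O(\eta)$ are absolute and independent of $C_*$. By (S2), $\tilde Q\circ H$ agrees outside a set of measure $2\eta$ with a function $\hat Q(\varphi,\theta,z)$ which is constant on small dyadic cubes. Let $m$ be a large integer, to be chosen later. Put $q'=n$ and $n'=mn$.

\medskip\noindent\emph{Step 1. The perturbation.}
We use Theorem C with $23r+1$ bits. For now, $\Psi$ is the flow of any field satisfying the bound of that theorem. Let $G_*$ exchange the $23r$ bits of $z$ of depth at most $r$ with the first $23r$ listed bits of $w$. Take $G_t$ from Lemma~\ref{l.bits}, with $\delta$ so small that the $\delta$-neighborhood of the discontinuities of $\hat Q$ has measure less than $\eta$.

Fix smooth functions $\alpha,\beta,\chi\colon[0,1]\to[0,1]$ such that:
\begin{itemize}
\item $\alpha=0$ on $[1-\frac34\eta,1-\frac14\eta]$ and $\alpha=1$ outside $[1-\frac56\eta,1-\frac16\eta]$;
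\item $\beta=0$ to the left of $1-\frac23\eta$ and $\beta=1$ to the right of $1-\frac13\eta$;
\item $\chi=1$ on $[2\eta,1-2\eta]$ and $\chi=0$ outside $[\eta,1-\eta]$.
\end{itemize}
Fix also a smooth $1$-periodic function $c$ with $c(t)=t$ on $[0,1-\eta]$. Define functions on $\T$ by
\[
S_0(e)=\chi(e)\big(me-c(me)\big)\quad(0\le e\le1),\qquad S_1(e)=S_0(e+1/m)-S_0(e).
\]
Since $c(me)$ has period $1/m$, we have $\|S_1\|_{C^1}\le C(\eta)$. The formula
\[
S(\theta,e)=S_0(e-\theta/m)+\beta(\theta)S_1(e-\theta/m),\qquad0\le\theta\le1,
\]
defines a smooth function on $\T^2$ with $|\partial_\theta S|\le C(\eta)$. Let $\tilde R$ be the translation by $(1/q,1/n,1/n',0,0)$, and set
\[
K(\varphi,\theta,e,z,w)=\big(\varphi,\theta,e,G_{\alpha(\theta)}(z,\Psi^{S(\theta,e)}w)\big),\qquad f'=HK\tilde RK^{-1}H^{-1}.
\]
Then $K\tilde RK^{-1}=\tilde RE$, where $E$ acts on $(z,w)$ by
\[
G_{\alpha(\theta+1/n)}\circ(\mathrm{id}\times\Psi^{\Delta})\circ G_{\alpha(\theta)}^{-1},\qquad
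\Delta=\big(\beta(\theta+\tfrac1n)-\beta(\theta)\big)S_1(e-\theta/m).
\]
Here $\|\Delta\|_{C^1}\le C(\eta)/n$, and both values of $\alpha$ vanish near the support of $\Delta$. Elsewhere $E$ is, up to a translation in $\theta$, the time-$1/n$ map of a field of $C^1$ norm $C(\eta)r$. Hence $d_{C^1}(E,\mathrm{id})\le C(\eta)r/n$. The support of $E$ and its image under $\tilde R$ lie in the region of (S3). Finally $H\tilde RH^{-1}\to f$ as $m\to\infty$. This proves item 1 for large $m$.

\medskip\noindent\emph{Step 2. The new coordinates.}
The automorphism
\[
\Sigma(\varphi,\theta,e,z,w)=(e+\tfrac nq\varphi,\ \varphi,\ \theta,\ w,\ z)
\]
satisfies $\Sigma R'=\tilde R\Sigma$, where $R'=R_{n,n'}$. We precede it by two maps which commute with $R'$ and depend on large integers $b_0\ll b$.

Let $v=(n\varphi\bmod1,e,w)\in[0,1]^{25}$. Remove the first $25b$ bits of the first coordinate of $z$, and prefix $b$ of them to each coordinate of $v$. This is a piecewise affine, volume-preserving map of the cube of $(v,z)$. By the extension lemma it agrees, outside a set of measure $\eta/4$, with a compactly supported conservative diffeomorphism. Let $J_1$ apply this diffeomorphism in each slab $i/n\le\varphi\le(i+1)/n$.

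The bits of $z$ which land at depths $b_0+1,\dots,b$ of $e$ form a number $t(z)\in[0,1)$. Let $s\colon N\to[0,n)$ be smooth and equal to $\lfloor nt(z)\rfloor$ outside a set of measure $\eta$. Let $J_2$ translate each point by $s(z)(1/n,1/n',0,0,0)$. Put $H'=HK\Sigma J_1J_2$, so that $f'=H'R'H'^{-1}$.

For large $m$, the function $S$ vanishes on the image of $\{|\theta|\le\eta/2\}$ under $\Sigma J_1J_2$. Thus the new (S3) holds with $\Lambda'$ \emph{independent of $m$ and $\Psi$}.

Consider two points with the same $(\varphi,\theta,z)$, whose $J_2$-images avoid the exceptional set of $J_1$. Their images under $\Sigma J_1J_2$ have the same $(e,w)$ and are $O(2^{-b})$ apart. The Lipschitz constant of $HK$ in the variables $(\varphi,\theta,z)$ is bounded independently of $m$ and $\Psi$. Since $H'$ preserves volume and the partitions are regular, a choice of $b$ independent of $m$ and $\Psi$ ensures:
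\begin{equation}\label{e.hide}
(\tilde Q\vee\cE_{k+1})\circ H'\text{ is a function of }(\varphi,\theta,z)\text{ off a set of measure }\eta/2.
\end{equation}
We now fix $0<\epsilon<\epsilon_0(\Lambda')/3$.

\medskip\noindent\emph{Step 3. The choice of the flow.}
Let $(\omega_i)$ have the law of $(\omega\circ T^{in})_{i\in\Z}$. This process has zero entropy. We claim that, for large $m$, Theorem C can be applied so that:
\begin{enumerate}
\item[(a)] for $0\le i\le m$, the first $23r$ listed bits of $\Psi^iw$ spell $\omega_i$ with probability at least $1-\eta$;
\item[(b)] with probability $1-O(\eta)$, the word $\omega_{[0,m]}$ is a function of the cube of generation $\lceil\epsilon m\rceil$ containing $w$.
\end{enumerate}
Let $l=\lfloor\epsilon'm\rfloor$, with $\epsilon'<1$ so small that the images of these cubes under $\Psi^t$, $0\le t\le l$, have diameters tending to zero as $m\to\infty$. Let $U_i=U_0+i\bmod l$, with $U_0$ uniform and independent of $(\omega_i)$. For a $\{0,1\}$-valued function $\phi$, consider the codeword
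\[
\big(\phi(U_i,\omega_{[i-m,i+m]})\big)_{1\le i\le l},
\]
which is determined by the datum $(U_0,\omega_{[-m,2m]})$.

Take two data with different $\omega_{[0,m]}$. For each $i$ they give different arguments of $\phi$, and the $l$ arguments coming from one datum are distinct. So at least $l/3$ of these $l$ pairs of arguments are mutually disjoint. For random $\phi$, the two codewords therefore differ in at least $l/10$ places, except with probability exponentially small in $l$. By (F2), one $\phi$ achieves this for all such pairs in a set of data of probability $1-\eta$.

Put $\xi_i=\xi_{i-1}+\phi(U_i,\omega_{[i-m,i+m]})\bmod2$, with $\xi_0$ an independent uniform bit. The process $(\omega_i,\xi_i)$ is stationary with uniform marginal. Theorem C applied to it gives (a). The orbit of the center of the cube containing $w$ gives each of $\xi_0,\dots,\xi_l$ correctly with probability at least $1-2\eta$. By Markov's inequality, with probability $1-O(\eta)$ it gives the codeword with fewer than $l/20$ errors. This proves (b).

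\medskip\noindent\emph{Step 4. The new partitions.}
Let $p$ be uniform in $B_{n,n'}$, let $s=s(z(p))$, and write $\Sigma J_1p=(a,e,z,w)$ with $a=(\varphi,\theta)$. This point is uniform in $\{0\le\theta<1/n,\ 0\le e<1/m\}$. Couple $(\omega_i)$ to $w$ as in Step 3, independently of the other coordinates. Put
\[
a_t=a+t(1/q,1/n),\qquad Y_t=\hat Q(a_t,\omega_{\lfloor t/n\rfloor}*z).
\]
Let $t$ be uniform in $\{0,\dots,n'-1\}$ and let $i=\lfloor t/n\rfloor$. The point $\tilde R^t(a,e,z,w)$ is uniform in $M$, and the argument of $S_0$ there is $(me-\theta+i)/m$. So $S=i$ at this point with probability $1-O(\eta)$. By (a) and the choice of $G$,
\[
\tilde Q\big(HK\tilde R^t(a,e,z,w)\big)=Y_t\quad\text{with probability }1-O(\eta).
\]
Define $\bar Y_t$ like $Y_t$, after truncating the coordinates $v$ of $J_1p$ to $b_0$ bits. The argument of $\hat Q$ in $Y_t$ is uniformly distributed. Thus a choice of $b_0$ depending only on $\hat Q$ and $\eta$ gives $\bar Y_t=Y_t$ with probability $1-O(\eta)$. When $s$ is an integer, $J_2p=R'^sp$. As $s/n'<1/m$, the words
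\[
\big(\tilde Q(H'R'^tp)\big)_{0\le t<n'}\quad\text{and}\quad(\bar Y_{t+s})_{0\le t<n'}
\]
are $O(\eta)$-close. By (b), the second agrees with probability $1-O(\eta)$ with a function $F$ of the cube of generation $r_1=25b+\lceil\epsilon m\rceil$ containing $z(p)$.

We next compare the law of $F$ with a stationary law. Up to an error $O(\eta)$ in total variation, $s$ is uniform in $\{0,\dots,n-1\}$ and independent of $(\bar Y_t)$. Hence the law of $F$ is $O(\eta)$-close to that of $(Y_{t+s'})_{0\le t<n'}$, where $s'$ is uniform and independent of everything else.

For $a\in\T^2$, let $j(a)\in\{0,\dots,n-1\}$ be its level in the tower over $B_{q,n}$. On $\T^2\times X\times N$ with the product measure, the process
\[
Z_t=\hat Q\big(a_t,\ \omega(T^{t-j(a_t)}x)*z\big)
\]
is jointly stationary with $P(T^tx)$. If $0\le\theta<1/n$, then $j(a_{t_0})=0$ for some $0\le t_0<q$. Taking $\omega_i=\omega(T^{t_0+in}x)$ makes $Y_t=Z_t$ except at $q$ times in each period $n$. Moreover $a_{s'}$ is then uniform in $\T^2$. So the law of $F$ is $O(\eta)$-close to that of $(Z_t)_{0\le t<n'}$.

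By (S1), the $A$-component of $Z_0$ equals $P(x)$ with probability at least $1-C_*\eta_k-2\eta$. Copy $Z$ onto $X$ by (F3), obtaining a partition $\tilde P$. By (F1) there is a uniformly distributed $\tilde\omega\colon X\to\cD_{r_1}$ such that $F\circ\tilde\omega$ is $O(\eta)$-close to the $\tilde P$-name of length $n'$.

It remains to include $P^*_{k+1}$. For large $m$, by (F2), $2^{\epsilon m}$ of its names of length $n'$ carry measure $1-\eta$. Order each atom of $\tilde\omega$ according to these names, and cut it into $2^{23\lceil\epsilon m\rceil}$ consecutive pieces of equal measure. This gives a uniformly distributed $\omega'\colon X\to\cD_{r'}$, with $r'=r_1+\lceil\epsilon m\rceil$ and $\omega'(x)\subset\tilde\omega(x)$. The $P^*_{k+1}$-name is a function $F^*$ of $\omega'$ outside a set of measure $2\eta$. For $p\in B_{n,n'}$ and $0\le t<n'$, let $Q^*(H'R'^tp)$ be the $t$th letter of $F^*$ at the cube containing $z(p)$.

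Set $Q'=\tilde Q\vee Q^*$ and $P'=\tilde P\vee P^*_{k+1}$. The estimates above give (S1) with error $O(\eta)$, which fixes $C_*$. Since $Q^*\circ H'$ depends only on $(\varphi,\theta,z)$, (S2) follows from \eqref{e.hide}. Item 2 holds for large $m$, and item 3 follows from the choice of $\tilde P$.
\end{proof}

\subsection{Proof of Theorem B}
Start with $q=r=1$, $H=\mathrm{id}$, trivial partitions and $n$ large. Apply Proposition~\ref{p.step} repeatedly, and index the data by the order. Items 1 and 2 allow us to make $d_{C^1}(f_{k+1},f_{k+2})$ as small as we like in terms of $H_0,\dots,H_k$. We can thus arrange that $f_k$ converges in $C^1$ to a conservative diffeomorphism $f$ near the identity, and that $d_{C^1}(H_k^{-1}fH_k,R_k)\to0$. Since $R_k$ is an isometry, the derivatives of $f^n$ grow subexponentially.

By item 3, for each $j$ the projections of $P_k$ to $A_j$ converge to a partition $P_j^\infty$, which differs from $P_j$ on a set of measure $O(\eta_j)$. These partitions are compatible with the projections $A_{j+1}\to A_j$. They generate the $\sigma$-algebra of $X$, because $P_j$ refines $P^*_j$. The $Q_j$ generate that of $M$.

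By (S1), the laws of the names of length $L$ of $(f_k,Q_k)$ and $(T,P_k)$ differ by $O(L\eta_k+L/n_k)$ in total variation. Project to $A_j$ and let $k\to\infty$. As $Q_j$ is regular, the processes $(f,Q_j)$ and $(T,P_j^\infty)$ have the same law. These identifications are compatible as $j$ varies, so they define an isomorphism. \qed

\section{Construction of the flow}

We now prove Theorem C. The notation of the previous section is no longer in force. Vector fields are Lipschitz and divergence-free, and will be smoothed at the end. The proof has four steps.

\subsection{Geometric}\label{ss.geo}
Let $I=[0,1]$. A homeomorphism of $I^d$ has \emph{cost at most $L$} if it is the time-one map of a field, compactly supported in $(0,1)\times(0,1)^d$, which is $L$-Lipschitz in time and in space. We use three elementary properties.
\begin{itemize}
\item Concatenating $j$ fields multiplies the bound in space by $j$ and the bound in time by $j^2$.
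\item Rescaling to a cube of side $\rho$ keeps the bound in space and multiplies the bound in time by $\rho$. Fields with disjoint supports can run simultaneously.
\item A map of cost at most $L$, with $L\geq1$, is a product of $O(L)$ maps of cost at most~$1$.
\end{itemize}

A point is \emph{$g$-safe at depth $D$} if, in each coordinate, the bits of depths $D+1,\dots,D+g$ are not all equal. It is then at distance at least $2^{-D-g}$ from the boundary of its cube of generation $D$. The unsafe points have measure $O(2^{-g})$. In this subsection, constants depend only on $d\geq2$, and $g\ge2$.

\begin{lemma}\label{l.cheap}
Each of the following maps of $I^d$ agrees with a map of cost $2^{O(g)}$ at the indicated points:
\begin{enumerate}
\item[(a)] an orientation-preserving isometry, at points at least $2^{-g}$ from the boundary;
\item[(b)] a translation modulo $\Z^d$, at points which, like their images, are at least $2^{-g}$ from the boundary;
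\item[(c)] a permutation by translations of the cubes of a grid of mesh at least $2^{-g}$ which tiles a box, at points at least $2^{-2g}$ from the faces of the grid. The new map is supported in that box.
\end{enumerate}
\end{lemma}

\begin{proof}
On $[-1,1]^2$ consider the Hamiltonian $h=\|\cdot\|_{\ell^p}^2$, with $p$ a large even multiple of $2^g$. Its field is $O(p)$-Lipschitz. By homogeneity all its orbits have the same bounded period, and by symmetry a quarter of that period gives a quarter turn. Multiply the field by a cutoff function of $h$ and of the other $d-2$ coordinates. We obtain a quarter turn with margin $2^{-g}$ at cost $2^{O(g)}$. Quarter turns generate the isometries in (a).

An affine conjugacy gives half turns of boxes with sides at least $2^{-g}$. If two adjacent boxes have a box as their union, a half turn of each followed by a half turn of the union interchanges them by translations. Doing this in each coordinate proves (b); a box thinner than $2^{-g}$ contains no relevant point and its half turn is omitted. For (c), write the permutation as a product of $2^{O(g)}$ adjacent transpositions.
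\end{proof}

In the next lemma the coefficient of $c$ does not depend on the precision $g$. The whole construction rests on this.

\begin{lemma}\label{l.perm}
For $d\ge6$ there is $A\geq 1$ with the following property. Let $a\ge g+A$ and $c\ge1$. Let $\pi$ permute by translations the cubes of generation $a+c$ of $I^d$, preserving each cube of generation $a$. Then there are maps $\pi_\sigma$, $0\le\sigma<2^g$, of cost at most
\[
A(c+c^22^{-a})+2^{Ag},
\]
such that if $y$ is $g$-safe at depths $0$ and $a+c+3$, then for all but $A$ values of $\sigma$ we have $\pi_\sigma=\pi$ on the cube of generation $a+A(c+g)$ containing $y$.
\end{lemma}

\begin{proof}
Call the cubes of generation $a$ \emph{blocks} and those of generation $a+c$ \emph{cells}. The \emph{core} of a cell is the concentric cube of half the side. Let $L=\operatorname{diag}(2,\frac12,1,\dots,1)$.

\medskip\noindent\emph{Stretching in bounded space.}
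There is a smooth, compactly supported, conservative flow $\Phi^t$ on $\R^d$ such that the embeddings $\Phi^tL^{-t}$ of $L^tI^d$ have first and second derivatives bounded uniformly in $t$.

To see this, take the mapping torus of a hyperbolic matrix in $SL(2,\Z)$ with positive eigenvalues. It is a compact quotient of $\R^3$ with the metric $4^{x_3}dx_1^2+4^{-x_3}dx_2^2+dx_3^2$. The flow $\Phi^t$ of $\partial_{x_3}$ descends to it, and $\Phi^tL^{-t}$ is an isometry of this metric. By Whitney's theorem the quotient embeds in $\R^d$. The normal bundle is stably trivial of rank at least $3$ over a $3$-manifold, hence trivial. Reparametrize one normal coordinate so that the volume is a product near the zero section. Extend the flow as a product and cut it off by a function of the normal coordinates. A small cube in these coordinates has the required property. Conjugate by the extension lemma, and rescale, to make it the standard cube.

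\medskip\noindent\emph{Routing the cores.}
We claim that any permutation of the cells of a block is realized on their cores, by translations, by a map $B$ supported in a fixed dilate of the block, which is $e^{O(c)}$-Lipschitz and has cost $O(c+c^22^{-a})$.

By K\"onig's edge-coloring theorem, a permutation of a finite product $E\times E'$ is a composition of three permutations, changing only the $E$, the $E'$ and the $E$ coordinate respectively. So we may assume that only $x_1$ changes. Applied repeatedly, the same fact gives the network of Bene\v s \cite{Be}: our permutation is a composition of permutations each of which changes only one bit of $x_1$, in the order $c,c-1,\dots,1,1,\dots,c$.

Identify the block with $I^d$. Parametrize $\Phi^{-j}I^d$, for $0\le j\le c$, by the box $L^{-j}I^d$, which is again tiled by cells. In these parametrizations $\Phi^{-1}$ is $L^{-1}$. It sends two cells differing in the last bit of $x_1$ onto the union of two cells differing in the last bit of $x_2$. The extension lemma gives two fixed maps, supported in such a union, which send the images of the old cores onto the new cores, with linear part $L$, in the two possible orders. We choose the order separately in each union. Do this $c$ times with $\Phi^{-1}$, and then symmetrically $c$ times with $\Phi^1$. This runs the network, and the total linear part on each core is the identity. In the original scale there are $O(c)$ steps, with bounds $O(1)$ in space and $O(2^{-a})$ in time. The claim follows.

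\medskip\noindent\emph{Moving everything else.}
Cut each cell into $8^d$ equal pieces, and call $[\frac38,\frac12]^d$ the central one, in units where cells have side $1$. Blocks containing safe points have their dilates inside $I^d$, and we ignore the others. Every permutation is a product of two involutions. Thus $\pi$ is a product of boundedly many maps of the following kind: in a family of blocks with disjoint dilates, the cells are paired off, possibly not all, and the pieces in one given position are exchanged within each pair. By Lemma~\ref{l.cheap}(c), applied in each cell, we may assume that this position is the central one.

Choose $B$ as above in each block, so that paired cores go to adjacent cells. The required map is $B^{-1}\tau B$, where $\tau$ exchanges the central pieces of these adjacent cells and fixes all other points.

Put $\delta=2^{-g-6}$. In each pair of adjacent cells take the grid of mesh $\delta$, translated by $\sigma2^{-g}\delta(1,\dots,1)$. Exchange the grid cubes contained in the two central pieces by Lemma~\ref{l.cheap}(c). We get a map $\tau_\sigma$ of cost $2^{O(g)}$. It equals $\tau$ at the points whose distance is at least $2\delta$ from the boundaries of those pieces, in the supremum norm, and at least $2^{-g}\delta/4$ from the grid.

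If $y$ is safe, then $By$ is at least $8\delta$ from those boundaries, because $B$ translates cores to cores. For all but $2d$ values of $\sigma$, it is at least $2^{-g}\delta/2$ from the grid. For these values $B^{-1}\tau_\sigma B=B^{-1}\tau B$ on the cube of generation $a+A(c+g)$ containing $y$. This map sends that cube to a dyadic cube and preserves safety. Composing the boundedly many factors gives $\pi_\sigma$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.bits}]
Take $g$ large in terms of $\eta$, and put $a=g+A$ and $a'=a+\lceil\log_2n\rceil$. Enlarging $n$ by a bounded factor, assume $n\ge2a'$. A permutation of the bits of depths in $(0,n]$ is a product of three, supported in $(a',n]$, $(0,2a']$ and $(a',n]$: first bring the deep bits destined for $(0,a']$ into $(a',2a']$, then fill $(0,a']$, then arrange the rest. Split the middle factor in the same way, using $(a,2a']$ and $(0,2a]$.

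Lemma~\ref{l.cheap}(c) handles $(0,2a]$ at cost $C(\eta)$. Lemma~\ref{l.perm} handles $(a,2a']$ at cost $C(\eta)\log^2n$, and $(a',n]$ at cost $C(\eta)n$. By averaging over $\sigma$, each factor can be made correct outside a set of measure $O(2^{-g})$. Concatenate the five fields and mollify.
\end{proof}

\subsection{Combinatorial}
From now on a \emph{digit} is an element of $\{0,1\}^6$, so that a point of $I^6$ is a sequence of digits, and $A$ is the constant for $d=6$. The set $\cW_l$ of words of $l$ digits is identified with the group $(\Z/2^l)^6$. Fix a large $g_0$ and put
\[
g_k=g_0+\lceil2\log_2(k+1)\rceil,\qquad\gamma_k=2^{-g_k},\qquad\varepsilon=\sum_{k\geq0}g_k\gamma_k.
\]
Then $\varepsilon\to0$ as $g_0\to\infty$. Constants in $O(\cdot)$ are absolute. At level $k$, a word is \emph{safe} if it is $g_k$-safe at depth $0$, and a pair of words is safe if both are.

Let $G$ be a group $\cW_l$, or a product of two such groups of total length $l$, with $l\le2^k$ and all lengths at least $g_k$. We consider bijections $(a,\kappa,\lambda)\mapsto(b,\kappa',\lambda')$ of $G\times\cW_{l+2k}\times\cW_k$ of the form
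\begin{equation}\label{e.gate}
x=a-\phi(\kappa),\qquad(\kappa',\lambda')=S_3^xS_2^xS_1^x(\kappa,\lambda),\qquad b=x+\phi'(\kappa').
\end{equation}
Here $\phi,\phi'$ are functions with values in $G$. The permutations $S_1^x,S_3^x$ change only the last $2k$ digits of the word $(\kappa,\lambda)$. The permutation $S_2^x$ fixes the second component, called the \emph{label}. When the label is $\tilde\lambda$, it changes only the last $c(\tilde\lambda)+k$ digits of the first component, for some function $c\colon\cW_k\to\{0,\dots,l\}$.

\begin{lemma}\label{l.gate}
Let $k$ be large in terms of $g_0$. Let $F\colon G\times G\to[0,\infty)$ have all row and column means at most $1$. There is a bijection \eqref{e.gate} such that, for every $(a,b)$, at least
\[
(1-O(\gamma_k))\,F(a,b)\,64^{3k}
\]
pairs $(\kappa,\lambda)$ lead from $a$ to $b$ in such a way that $x$, $\kappa$ and the label $\tilde\lambda$ are safe and $c(\tilde\lambda)\le1+\log_{64}^+F(a,b)$.
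\end{lemma}

\begin{proof}
Put $E=64^k$, $\gamma=\gamma_k$ and $\delta=\gamma/(l+1)$. Replacing $F$ by $(F+\gamma)/(1+\gamma)$, we may assume $F\ge\gamma/2$.

By Chernoff's inequality, a sum of independent variables in $[0,M]$ with mean at most $S$ deviates from its mean by more than $\delta S$ with probability at most $2e^{-\delta^2S/3M}$. We use this $e^{O(2^k)}$ times, always with $S/M\ge E$. Since $\delta^2E\gg2^k$, all the estimates can be achieved simultaneously.

The \emph{class} of $(a,b)$ is the least integer $c\ge0$ with $F(a,b)\le64^c$. It is at most $l$. Let $F_c$ equal $F$ on class $c$ and zero elsewhere. Let $R_c(a)$ be its row means and $p_c$ its mean. Write $\kappa\sim_c\kappa'$ if the two words agree except in their last $c+k$ digits. The equivalence classes, called $c$-balls, have $64^cE$ elements.

Choose all values of $\phi$ and $\phi'$ independently and uniformly. We may then assume the following, together with the analogues of (i) and (ii) for columns.
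\begin{enumerate}
\item[(i)] The mean of $F_c(a,x+\phi'(\cdot))$ on any $c$-ball is at most $R_c(a)+\delta$.
\item[(ii)] The mean of $R_c(x+\phi(\cdot))$ on any $0$-ball is at most $p_c+\delta$.
\item[(iii)] For $(a,b)$ of class $c$, at least $(1-O(\gamma))64^cE^3$ pairs $\kappa\sim_c\kappa'$ satisfy $a-\phi(\kappa)=b-\phi'(\kappa')$, with this element and $\kappa$ both safe.
\end{enumerate}
For (iii), first choose $\phi$ so that a proportion $1-O(\gamma)$ of the $\kappa$ meet the safety conditions. The count is then a sum over $\kappa'$ of independent variables bounded by $64^cE$, with the stated mean.

Since $\sum_c(p_c+2\delta)\le1+2\gamma$, there are disjoint sets $\Lambda_c$ of safe labels with $|\Lambda_c|\ge(1-O(\gamma))(p_c+2\delta)E$. Let $c(\cdot)$ equal $c$ on $\Lambda_c$ and zero on the other labels. An \emph{edge} is a tuple $(x,\kappa,\kappa',\tilde\lambda)$ with $x,\kappa$ safe, $\kappa\sim_c\kappa'$ and $\tilde\lambda\in\Lambda_c$, where $c$ is the class of $(a,b)=(x+\phi(\kappa),x+\phi'(\kappa'))$. Give it the weight
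\[
\vartheta F(a,b)\big/\big(64^c|\Lambda_c|\big).
\]
For a suitable $\vartheta=1-O(\gamma)$, (i)--(iii) show that:
\begin{itemize}
\item the edges with given $(x,\kappa)$ weigh at most $(1-\gamma)E$;
\item so do the edges with given $(x,\tilde\lambda)$ and with $\kappa$ in a given $0$-ball;
\item both statements hold with $\kappa'$ in place of $\kappa$;
\item the edges with given $(a,b)$ weigh at least $(1-O(\gamma))F(a,b)E^3$.
\end{itemize}
Round the weights to adjacent integers, independently and without bias. We obtain a multiset of edges with the same properties, the upper bounds becoming $E$.

We can now assign to each edge a word $\lambda\in\cW_k$, injectively among edges with the same $(x,\kappa)$, and a word $\tilde\kappa\sim_0\kappa$, injectively among edges with the same $(x,\tilde\lambda)$. Assign $\lambda'$ and $\tilde\kappa'\sim_0\kappa'$ likewise. For each $x$ the three partial maps
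\[
(\kappa,\lambda)\mapsto(\tilde\kappa,\tilde\lambda)\mapsto(\tilde\kappa',\tilde\lambda)\mapsto(\kappa',\lambda')
\]
are injective and change only the permitted digits. Extend them to permutations $S_1^x,S_2^x,S_3^x$ with the same restrictions.
\end{proof}

\subsection{Hierarchical}\label{ss.hier}
We construct a time-dependent motion of $(u,s,y)\in I^6\times I^6\times I^6$, in discrete steps called \emph{ticks}. The data are stored in $y$ and transported by $(u,s)$.

After $g_0$ we fix a large integer $p$. From now on, constants $C$ depend only on $g_0$ and $p$. Let $k_0$ be the least integer which exceeds a large constant $C$ and satisfies $2^{k_0}\ge100Ar$. Let $k_1>k_0$ be arbitrary. Put
\[
\ell_k=2^k,\qquad n_k=2^{k+p},\qquad D_k=2^{k+12}.
\]

\subsubsection{Registers and gates}
\emph{Zone $k$} consists of the depths in $(D_k,2D_k]$. A word \emph{sits at $D$} if its last digit has depth $D$. We distinguish in $y$ words $\sP_k$ ($k_0\le k\le k_1$) and $\sK_k$ ($k_0\le k<k_1$), called \emph{registers}. They sit at $\frac54D_k$ and $\frac54D_k+2\ell_k$, and have lengths $l_k$ and $l_k'$, where
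\[
l_{k_0}=g_{k_0}+\lceil r/6\rceil,\qquad l'_k=l_k+3k+g_k,\qquad l_{k+1}=l_k+l_k'+3k+g_k.
\]
The choice of $k_0$ gives $l_{k+1}\le\ell_k/(10A)$. All other digits of $y$ are called \emph{filler}. The map $\pi_r$ reads the $r$ bits of $\sP_{k_0}$ which follow its first $g_{k_0}$ digits.

For $k_0\le k<k_1$, the \emph{gate} $(k,i)$ starts at tick $in_k$. It acts on \emph{data} and a \emph{key}:
\[
i\text{ even: data }\sP_k,\text{ key }\sK_k;\qquad
i\text{ odd: data }(\sP_k,\sK_k),\text{ key }\sP_{k+1}.
\]
The key has the form $(\sigma,\kappa,\lambda)$, where the \emph{seed} $\sigma$ has $g_k$ digits. The gate fixes $\sigma$ and applies a bijection \eqref{e.gate}. This bijection will depend on the parity of $i$ and on the \emph{control}, which is the content of the zones below index $k$ just before tick $in_k$. Gates which start at the same tick act on disjoint registers.

The \emph{stations} of level $k$ are the multiples of $\ell_k$ in $[\frac54D_k,\frac52D_k]$. We number the stations $\frac32D_k+2j\ell_k$ by $j=0,\dots,4$. To \emph{move} a word is to exchange it with the word of the same length sitting at the destination. The gate is executed as follows.
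\begin{enumerate}
\item[1.] Move the key to station $0$ and the data to stations $1$ and (if needed) $2$. Translate the data by $-\phi(\kappa)$.
\item[2.] Move the key to station $4$ and apply $S_1^x$.
\item[3.] Move the label to station $3$, apply $S_2^x$, and move the label back.
\item[4.] Apply $S_3^x$ and move the key back to station $0$.
\item[5.] Translate the data by $\phi'(\kappa')$ and move all registers back.
\end{enumerate}
At the end the filler is restored. Each move is a product of boundedly many \emph{hops}, which are exchanges between stations at distance $\ell_k$ or $2\ell_k$. As intermediate stations we use only odd multiples of $\ell_k$, where there is only filler.

We call the translations of single words and the three permutations \emph{operations}. Allow $66\ell_k$ ticks for each hop, starting at a multiple of $2\ell_k$. Allow for each operation a dyadic interval of $\ell_k$ ticks, called its \emph{round}. With a fixed timetable the gate then fits in a \emph{window} $[in_k,in_k+N_0\ell_k)$, where $N_0$ is absolute. We take $2^p>4N_0$. A window of level $k$ then meets no odd window of level $k-1$. Consequently:
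\begin{equation}\label{e.closed}
\text{during a window of level $k$, the zones $j<k$ evolve by themselves.}
\end{equation}

Each operation takes place in a dyadic cube of $I^6$, its \emph{chamber}. For a translation, the chamber is specified by the digits preceding the translated word, and we use Lemma~\ref{l.cheap}(b). For a permutation, it is specified by the digits preceding $\kappa$, and we use Lemma~\ref{l.perm}, reading the index of the variant from the first coordinate of the seed. In that lemma $g=g_k$, $a\ge k$, and $c$ is $2k$ or $2k+c(\tilde\lambda)$, so $c\le2^a$. In every case the control and the chamber determine the map to be applied.

The filler is \emph{admissible} if it is $g_k$-safe at the depths $D$, $D+3$ and $D-j$, whenever the digits concerned are filler. Here $D$ ranges over the stations of level $k$, and $j\in\{k,l_k,l_k',l_{k+1}\}$. Admissible fillers have measure $1-O(\varepsilon)$.

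Suppose that the bijection comes from Lemma~\ref{l.gate} for a function $F$, that the filler is admissible, and that $a,b$ are safe. A key leading from $a$ to $b$ is \emph{valid} if $(\kappa,\lambda)$ is counted in that lemma, and its seed is safe and avoids the exceptional values in the three uses of Lemma~\ref{l.perm}. Apart from the control, this depends on the filler only in zone $k$. The number of valid keys is at least
\begin{equation}\label{e.valid}
(1-O(\gamma_k))\,F(a,b)\,64^{3k+g_k}.
\end{equation}
With a valid key, each operation has exactly the intended effect and leaves the digits beyond zone $k$ unchanged, whatever they are.

\subsubsection{Choice of the gates}
For the moment regard gates as instantaneous. Fix an admissible filler. We choose the bijections, together with a random bi-infinite \emph{history} of the registers, adding the registers in the order $\sP_{k_0},\sK_{k_0},\sP_{k_0+1},\dots$. We maintain the following properties.
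\begin{itemize}
\item The contents are safe, and they evolve by the gates already chosen, with valid keys. The only exception is that the data of the gates still to be chosen are overwritten at the times of those gates.
\item At each time, the law of the joint content has density at most $\Gamma$ with respect to the uniform law.
\item When $\sP_k$ has just been added, the law is invariant under a time shift by $n_k$ and depends only on the filler in zones $j<k$.
\end{itemize}
To begin, between ticks $in_{k_0}$ and $(i+1)n_{k_0}$ let $\sP_{k_0}$ contain an independent uniform safe word of length $g_{k_0}$, then $\omega_i$, then independent uniform bits. Thus $\Gamma=1+O(\gamma_{k_0})$.

Suppose $\sP_k$ has just been added, and let $i$ be even. Let $\zeta$ be the content of the control registers of the gate $(k,i)$, and let $a,b$ be the data before and after they are overwritten. Both $(\zeta,a)$ and $(\zeta,b)$ have density at most $\Gamma$, the latter because the lower gates at this tick act bijectively on $\zeta$. Write the density of $(\zeta,a,b)$ as $\Gamma F_\zeta(a,b)$. Then Lemma~\ref{l.gate} applies to each $F_\zeta$, and we use it to define the even gates.

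Given the history so far, draw the key uniformly among the valid keys leading from $a$ to $b$, independently for each even $i$. By \eqref{e.valid}, the triple $(\zeta,a,\text{key})$ has density at most $(1+O(\gamma_k))\Gamma$. Let $\sK_k$ contain this key during the $n_k$ ticks before $in_k$, and its image during the $n_k$ ticks after. In that period the joint content evolves bijectively, so the density bound persists.

At odd $i$ the pair $(\sP_k,\sK_k)$ is now overwritten. Repeat the same step with these data and the new $\Gamma$. This defines the odd gates and the history of $\sP_{k+1}$, which is overwritten at the multiples of $n_{k+1}$. The induction is complete, and at the end $\Gamma=1+O(\varepsilon)$.

Let $F_{k,i}$ be the value of $F_\zeta(a,b)$ at the gate $(k,i)$ of the history, and let $I_{k,i}=[in_k,(i+1)n_k)$.

\begin{lemma}\label{l.sum}
Almost surely, for every gate $(k,i)$,
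\[
\sum_{I_{j,i'}\subset I_{k,i}}\log^+F_{j,i'}=O(\ell_k).
\]
\end{lemma}

\begin{proof}
Suppose first that $F_{k,i}>1$. The triple $(\zeta,a,b)$ has $O(\ell_k)$ digits, so its observed value has probability at least $F_{k,i}e^{-O(\ell_k)}$. This value determines the triple and the key of every gate with $I_{j,i'}\subsetneq I_{k,i}$. By \eqref{e.valid}, each such key was drawn uniformly from at least $\max(1,F_{j,i'})$ possibilities. Conditioning in the order of the drawings, the same probability is at most $\prod\max(1,F_{j,i'})^{-1}$. Comparing the two bounds proves the estimate.

In general, apply this to the maximal intervals $I_{j,i'}\subset I_{k,i}$ with $F_{j,i'}>1$. They are disjoint, so their $\ell_j$ add up to at most $\ell_k$.
\end{proof}

\subsubsection{Transport}
We index ticks by $2$-adic integers $t$, with valuation $\val(t)$, and ignore the null set $\Z\subset\Z_2$. Put $E_j=2^{j+10}$. The \emph{flip} $\sF_j$ exchanges the first $E_j$ digits of $u$ and $s$. The \emph{shift} $\mathsf L$ removes the first digit of $u$ and prefixes it to $s$. In the \emph{free motion} of $(u,s)$, tick $t$ applies $\sF_{\val(t)}$ and then $\mathsf L$.

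\begin{lemma}\label{l.period}
In the free motion, a digit at depth at most $2^{j+9}$ is back in the same place $2^{j+1}$ ticks later.
\end{lemma}

\begin{proof}
Let $U_j$ be the motion strictly between the flips at two consecutive multiples of $2^j$. Then $U_0=\mathsf L$ and $U_{j+1}=U_j\sF_jU_j$. Let $\sF$ exchange $u$ and $s$ entirely. It commutes with the involutions $\sF_j$, and $\sF\mathsf L\sF=\mathsf L^{-1}$. By induction $(U_j\sF)^2=\mathrm{id}$.

Depths change by at most one per tick, and at multiples of $2^j$ the flip agrees with $\sF$ down to depth $E_j$. Starting at such a multiple, digits of depth at most $E_j-2^{j+1}$ therefore return after $2^{j+1}$ ticks. The lemma follows for all starting times, because down to depth $E_j$ the rule has period $2^{j+1}$.
\end{proof}

Consider a hop of level $k$ between stations $D<D'$, for words of length $j$, starting at tick $t$. Of the two words of length $j$ sitting at $D$ in $u$ and $s$, call \emph{carrier} the one which is in $s$ after the flip at $t$. No flip reaches it strictly between $t$ and $t+2\ell_k$, so it sits at $D'$ at tick $t+D'-D$. By Lemma~\ref{l.period} it is back at tick $t+64\ell_k$. At these three ticks, before the flip, exchange the carrier with the word of $y$ at the same depths. This performs the hop and restores the carrier.

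Carriers of different levels do not meet, by \eqref{e.closed}. A carrier of level $k$ stays within $64\ell_k$ of its stations. The only $E_i$ in this range is $2D_k$. Flips ending there occur at multiples of $\ell_k$, when the carrier sits at a multiple of $\ell_k$. So at those times it is not cut, and it misses the $g_i$ digits following $E_i$.

A \emph{tail exchange at depth $D$} exchanges all digits beyond $D$ of two of the sequences $u,s,y$. On each cube of generation $D$ it is an orientation-preserving isometry, so Lemma~\ref{l.cheap}(a) realizes it at safe points. An exchange with a carrier consists of tail exchanges at $D-j$ and $D$, for which we use precision $g_k$. The flip $\sF_j$ consists of one at $E_j$, with precision $g_j$, and one at depth $0$, with precision $g_0$. By the extension lemma, a fixed map realizes $\mathsf L$ at points which are $g_0$-safe at depths $0$ and $1$.

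Call $(u,s)$ \emph{admissible} at a given starting tick if along its free motion, before and after each flip, both sequences are:
\begin{itemize}
\item $g_0$-safe at depths $0$ and $1$, and $\ell_k$-safe at depth $D_k$ for all $k\ge k_0$;
\item $g_j$-safe at depth $E_j$ when $\val(t)=j$;
\item $g_k$-safe at the depths $D-j$ and $D$ used by hops of level $k$, when $\ell_k$ divides $t$.
\end{itemize}
By Lemma~\ref{l.period}, at level $k$ these are only $O(g_k)$ distinct conditions of precision $g_k$ and $O(\ell_k)$ of precision $\ell_k$. Admissible pairs therefore have measure $1-O(\varepsilon)$.

A \emph{cycle} is a run of $n_{k_1}$ ticks starting at a multiple of $n_{k_1}$. Start it with independent uniform admissible $(u,s)$ and filler, and with the registers taken from the history at time $0$, after $\sP_{k_1}$ is overwritten and before any gate. Then
\begin{equation}\label{e.dom}
\text{the initial point $(u,s,y)$ has density at most }1+O(\varepsilon).
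\end{equation}
We call the resulting orbits \emph{good}. Along them all tail exchanges are safe, since every word that is exchanged is safe. If operations are performed instantaneously, a good orbit reproduces the history throughout the cycle. We refer to this as the \emph{ideal motion}.

\subsubsection{Scheduling}
Write the operation with round $J$, belonging to the gate $(k,i)$, as a product of $d_J$ maps of cost at most $1$ in its chamber. The factorization depends only on the map. Along a good orbit,
\[
d_J=O\big(\log^+F_{k,i}+k+2^{O(g_k)}\big).
\]
Each dyadic interval is the round of at most one operation, and $2^{O(g_k)}$ grows polynomially in $k$. By Lemma~\ref{l.sum} there is an integer $C_1\le C$ such that, for every round $J_0$,
\begin{equation}\label{e.carleson}
\sum_{J\subset J_0}d_J\le C_1|J_0|.
\end{equation}

Add $C_1$ \emph{slots} at the end of each tick. In each slot a good orbit applies the next factor of the unfinished operation of lowest level whose round contains the present tick. Every operation finishes within its round. Otherwise all slots of that round $J_0$ would be used by operations with $J\subset J_0$, with a factor still left, contradicting \eqref{e.carleson}.

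This schedule has the same outcome as the ideal motion. Indeed, a factor of level $k$ changes only digits beyond those specifying its chamber, and it is applied only when no lower operation is unfinished. Between two such factors, lower operations and lower hops act, in total, only on the first $D_k$ digits of $y$, independently of the later ones. Exchanges of level at least $k$ occur only at multiples of $\ell_k$, when no operation of level at most $k$ is in progress. Flips and shifts do not involve $y$.

Different good orbits have different schedules, and we need one vector field that serves them all. When an orbit applies a factor of level $k$, its \emph{active box} is the product of its cube of generation $D_k$ in $(u,s)$ with its chamber.

\begin{lemma}\label{l.consistent}
Consider two good orbits in the same slot, at ticks congruent modulo $n_{k+1}$. Suppose that the first applies a factor of level $k$, and that the second lies in its active box and has no unfinished operation of lower level. Then the second applies the same factor.
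\end{lemma}

\begin{proof}
For both orbits the first $D_k$ digits of $u,s,y$ are those of the ideal motion, with all lower operations begun so far completed. By \eqref{e.closed} these digits contain the whole content of the lower zones, including words in transit. That content has evolved invertibly since the window began. The two orbits therefore have the same control, and have had the same lower operations throughout the present round. So the same slots have been left for level $k$. They also have the same chamber, hence the same operation of level $k$.
\end{proof}

Fix a tick $t$ and a slot. For each $k$, take all active boxes of level $k$ of good orbits at ticks congruent to $t$ modulo $n_{k+1}$. By Lemma~\ref{l.consistent} each carries a well-defined factor. Boxes of different levels are disjoint, since otherwise one would contain the other, contrary to the same lemma.

In each box use the field of its factor, multiplied by a cutoff in $(u,s)$ which is supported in the box and equals $1$ at the points $\ell_k$-safe at depth $D_k$. The cutoff equals $1$ on good orbits, because during a window of level $k$ no carrier is near depth $D_k$. Its gradient is $O(2^{D_k+\ell_k})$, while the field has size $O(2^{-D_k-\ell_k})$. The sum over all boxes is thus divergence-free and $O(1)$-Lipschitz in space and time.

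To summarize, tick $t$ consists of the following maps, in order.
\begin{enumerate}
\item[(T1)] For $k=0,\dots,\val(t)$, at most three tail exchanges at depth at least $E_k$, of cost $2^{O(g_k)}$, depending only on $t\bmod n_{k+1}$.
\item[(T2)] Two fixed maps: the tail exchange at depth $0$, and the shift.
\item[(T3)] The $C_1$ slots. Their part of level $k$ has size $O(2^{-D_k})$ and depends only on $t\bmod n_{k+1}$.
\end{enumerate}
On a good orbit, $\pi_r=\omega_i$ throughout the ticks of $I_{k_0,i}$ after the window of the gate $(k_0,i)$, counting from the start of the cycle.

\subsection{Global: proof of Theorem C}
It remains to make the motion autonomous and to absorb the unbounded costs in (T1). We add a counter $(\psi,v)\in\T\times\T^4$, so that the total dimension is $23$.

\medskip\noindent\emph{The counter.}
Start with $I^4$ at level $0$. Cut each cube of level $j$ into $16$ equal cubes and shrink each about its center by the factor $1-\gamma_j$, to get the cubes of level $j+1$. The limit Cantor set $\mathcal C$ has measure $1-O(\varepsilon)$. Fix $v_*\in\mathcal C$, and let $Q_j$ be the cube of level $j$ containing it.

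Lemma~\ref{l.cheap}(c) gives a map $\Omega_j$, supported in $Q_j$ and of cost $2^{O(g_j)}$, which permutes its $16$ subcubes cyclically by translations. The composition $\Omega=\Omega_0\Omega_1\Omega_2\cdots$ is a translation on each cube of level $j$ other than $Q_j$. By induction it permutes the cubes of level $j$ in a single cycle. We may thus identify $\mathcal C$ with $\Z_2$ so that $v_*=0$, the map $\Omega$ is $t\mapsto t+1$, and the cubes of level $j$ are the classes modulo $16^j$.

Define a field $W$ on $N$ whose $\psi$-component is $1$, and which performs the following as $\psi$ runs through $[-\frac12,\frac12]$:
\begin{itemize}
\item on $[-2^{-2-k/4},-2^{-2-(k+1)/4}]$, the part of (T1) of index $k$;
\item on $[2^{-j-3},2^{-j-2}]$, the map $\Omega_j$;
\item on $[\frac14,\frac12]$, the maps (T2) and (T3).
\end{itemize}
The parts of index $k$ read the tick from $v$ through cutoff functions, with disjoint supports, of the cubes of level $k+p+1$. The gradients of these cutoffs are exponential in $k$, while the fields they multiply are doubly exponentially small.

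Let $\rho(\psi,v)$ be positively homogeneous of degree one about $(0,v_*)$, smooth and positive elsewhere, and equal to $|\psi|$ on the cone $|v-v_*|\le100|\psi|$. The part of (T1) of index $k$ vanishes unless $2^k$ divides $t$, so it is supported where $\rho\le C2^{-k/4}$. Its Lipschitz constant is at most $C2^{k/4}2^{O(g_k)}$. The field of $\Omega_j$ is supported where $\rho\le2^{-j}$, and has size $2^{O(g_j)}$ and Lipschitz constant $2^j2^{O(g_j)}$. Hence $W$ is divergence-free away from $\rho=0$, and
\begin{equation}\label{e.W}
|W|\le C\rho^{-1},\qquad|DW|\le C\rho^{-2}.
\end{equation}

\medskip\noindent\emph{Slowing down.}
Write $x=(\psi,v-v_*)$. Let $\Theta(x)=h(\rho(x))x/\rho(x)$, where $h$ is smooth with positive derivative on $(0,\infty)$, equals $\rho^{5/3}$ near $0$, and equals $\rho$ outside a small neighborhood of $0$. Extend $\Theta$ by the identity in $(u,s,y)$, and put
\[
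W'=(\Jac\Theta)\,\Theta^*W.
\]
This field is divergence-free, being obtained by pulling back the flux form of $W$. Near $x=0$ we have $\rho\circ\Theta\asymp|x|^{5/3}$ and $|D\Theta|\asymp|x|^{2/3}$. The entries of $(\Jac\Theta)D\Theta^{-1}$ are homogeneous of degree $8/3$ or $10/3$. By \eqref{e.W}, $|W'|\le C|x|$ there, and
\[
|DW'|\le C|x|^{5/3}|x|^{-5/3}+C|x|^{8/3}|x|^{-10/3}|x|^{2/3}+C|x|^{10/3}|x|^{-10/3}\le C.
\]
We used that the counter components of $W$ do not depend on $(u,s,y)$. Thus $W'$ is $C$-Lipschitz on $N$, and its flow is conjugate to a time change of that of $W$.

The factor of this time change is a function of $\rho$, and it slows $W$ by a constant times $\rho^{-2}$ near $\rho=0$. Along an orbit of $W$, once $v$ starts to change, both its old and its current values lie in the cone where $\rho=|\psi|$. So the return time $\tau(v)$ to $\{\psi=-\frac12\}$ can be computed along the segment of constant $v$. It is smooth away from $v_*$, with
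\[
|D^i\tau(v)|\le C|v-v_*|^{-1-i},\qquad i=0,1,2.
\]
In particular it is integrable. It depends only on $g_0$.

\medskip\noindent\emph{Catching up.}
We now prevent the delays from accumulating. Let $\tau_j$ be smooth, supported in $Q_j\setminus Q_{j+1}$, and equal to $\tau$ on the other $15$ subcubes of $Q_j$. We can take $\|\tau_j\|_{C^2}\le C8^j2^{O(g_j)}$. On $\mathcal C$ put
\[
\bar\tau_j=12^{-j}\sum_{0\le i<12^j}\tau_j\circ\Omega^i.
\]
The terms extend to translates of $\tau_j$ supported in distinct cubes of level $j$. Therefore $\bar\tau=\sum_j\bar\tau_j$ converges in $C^2(\T^4)$. On $\mathcal C$ we have $\tau_j-\bar\tau_j=\beta_j\circ\Omega-\beta_j$, where $\beta_j$ vanishes outside a set of Haar measure $(12/16)^j$. By the Borel--Cantelli lemma, $\beta=\sum\beta_j$ is almost everywhere a finite sum, and $\tau-\bar\tau=\beta\circ\Omega-\beta$.

Take a large constant $K>\sup\bar\tau$, and a smooth $\chi\ge0$ of integral $1$ supported in $(-\frac12,-\frac14)$. Divide $W'$ by $1+\chi(\psi)(K-\bar\tau(v))$. The new field $W''$ is $C$-Lipschitz and preserves this positive $C^2$ density, which we normalize to a probability. Its return time is $K+\tau-\bar\tau$, which on $\mathcal C$ equals
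\begin{equation}\label{e.roof}
K+\beta\circ\Omega-\beta.
\end{equation}
For $K$ large in terms of $g_0$, the invariant set over $\mathcal C$ has probability $1-O(\varepsilon)$, and on it the law of the current tick is within $O(\varepsilon)$ of Haar measure.

By \eqref{e.roof}, the number of ticks that elapse in time $\mathsf t$ differs from $\mathsf t/K$ by an amount bounded in terms of $\beta$ and the return time at the two endpoints. Their laws do not depend on $\mathsf t$. So there is $B$, depending only on $g_0$, such that for every $\mathsf t$ the difference is at most $B$ with probability $1-O(\varepsilon)$. We fix $p$ with $(N_0+B)2^{-p}\le\varepsilon$. Given $m$, we take $k_1$ with $(m+1)n_{k_0}\le\varepsilon n_{k_1}$.

\medskip\noindent\emph{Conclusion.}
Pick a random point for the invariant probability. Given its counter, the position $(u,s,y)$ at the start of its current cycle is uniform, since the flow preserves volume in these fibers. By \eqref{e.dom}, conditionally on the counter, we can couple the point with the history so that its orbit is the corresponding good orbit with probability $1-O(\varepsilon)$. Shift the indices of $(\omega_i)$ so that the current tick belongs to the interval of index $0$. The shift depends only on the counter, so by stationarity the process keeps its law.

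Let $0\le i\le m$. With probability $1-O(\varepsilon)$, at time $iKn_{k_0}$ the orbit is in the same cycle, in the interval of index $i$, and past the window of that interval. Then $\pi_r=\omega_i$.

The field $Kn_{k_0}W''$ has Lipschitz norm at most $C2^{k_0}\le Cr$, and the bits of $\pi_r$ have depth at most $Cr$. The successive conditional distribution functions of the invariant density define a $C^2$ diffeomorphism of $\T^5$, depending only on $g_0$, which sends it to Lebesgue measure. Conjugating by it makes the field divergence-free, changes the norm by a bounded factor, and does not affect $\pi_r$.

Finally, mollify. The resulting smooth fields have $C^1$ norm at most $Cr$, and their flows converge uniformly on $[0,m]$. Since $\pi_r$ is continuous almost everywhere, the error probabilities remain $O(\varepsilon)$. Choosing $g_0$ so that this is less than $\eta$ proves Theorem C. \qed

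\section{Proof of the corollaries}

\subsection{Vanishing exponents}
Ruelle's inequality \cite{Ru} bounds the entropy of a $C^1$ diffeomorphism by the integral of the sum of its positive Lyapunov exponents. A model with vanishing exponents thus has zero entropy. Theorem B gives the converse, and Corollary 1 follows. \qed

\subsection{Products with Bernoulli shifts}
For $h>0$, the time-$h$ map of the geodesic flow of a closed surface of curvature $-1$ preserves a smooth volume, has entropy $h$, and is Bernoulli \cite{OW}. By Ornstein's theorem \cite{O} it is isomorphic to every Bernoulli shift of entropy $h$. Its product with the diffeomorphism of Theorem B proves Corollary 2. \qed

\end{document}
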